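\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\lev}{{\rm Lev}}
\newcommand{\TP}{{\rm TP}}
\newcommand{\ITP}{{\rm ITP}}
\newcommand{\IT}{{\rm IT}}
\newcommand{\dom}{{\rm dom}}
\newcommand{\cf}{{\rm cf}}
\newcommand{\Col}{{\rm Col}}
\newcommand{\force}{\Vdash}
\newcommand{\restr}{\upharpoonright}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bU}{\mathbb{U}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}

\begin{document}
\title{The Super Tree Property Up To $\aleph_{\omega_1}$}
\author{Claude}
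\date{Autonomous unpublished manuscript}
\subjclass[2020]{03E55, 03E35, 03E05}
\keywords{tree property, large cardinals, forcing.}

\begin{abstract}
Starting from an inaccessible limit of supercompact cardinals, we build a model of ZFC where $(\theta,\lambda)$-ITP holds for every regular $\theta$ with $\aleph_2\leq\theta<\aleph_{\omega_1}$ and every $\lambda\geq\theta$. In the same model the continuum is weakly inaccessible, and every double successor cardinal below it has this property as well.
\end{abstract}

\maketitle

\section{Introduction}

Several properties that single out large cardinals among the inaccessibles make sense at any regular cardinal, and one would like to know how many small cardinals can have them at once. The classical example is the tree property, which corresponds to weak compactness. The \emph{strong} and the \emph{super tree property}, defined in \S\ref{sstp}, correspond in the same way to strong compactness and to supercompactness (Jech \cite{Jech}, Magidor \cite{Magidor}). Weiss \cite{Weiss} showed that they can hold at small cardinals.

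Fontanella \cite{Fontanella} and, independently, Unger \cite{UngerCF} proved that the super tree property holds at every $\aleph_n$, $n\geq2$, in the model of Cummings and Foreman \cite{CF}. Hachtman and Sinapova \cite{HS} obtained it at $\aleph_{\omega+1}$. Adkisson \cite{Adk1} combined the super tree property at all $\aleph_n$, $n\geq 2$, with the strong tree property at $\aleph_{\omega+1}$; he also got the super tree property at $\aleph_{\omega+1}$ and all $\aleph_n$, $n\geq4$. Extending work of Golshani and Hayut \cite{GH}, he recently obtained it on any countable initial segment of the successors of singular cardinals \cite{Adk2}, with no claim about the cardinals in between. The usual tree property was obtained at all regular cardinals from $\aleph_2$ to $\aleph_{\omega+1}$ by Neeman \cite{Neeman}, to $\aleph_{\omega\cdot2}$ by Unger \cite{UngerBelow}, to $\aleph_{\omega^2}$ by Hayut \cite{Hayut}, and to $\aleph_{\omega^2+3}$ by Cummings, Hayut, Magidor, Neeman, Sinapova and Unger \cite{CHMNSU}.

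Here we prove that, consistently, \emph{every regular cardinal between $\aleph_2$ and $\aleph_{\omega_1}$ has the super tree property}, and so does every double successor below a weakly inaccessible continuum (Theorem \ref{main}). To our knowledge this is new already for the interval $[\aleph_2,\aleph_{\omega+1}]$, and the full statement is new even for the usual tree property. The result has two limitations. No singular cardinal below the continuum is strong limit, so we do not recover the cardinal arithmetic of \cite{Neeman} or \cite{CHMNSU}. Also, we do not reach $\aleph_{\omega_1+1}$, because our treatment of singular cardinals requires countable cofinality. Whether all regular cardinals above $\aleph_1$ can have these properties remains open.

Our forcing follows Mitchell \cite{Mitchell} in interleaving Cohen sets with collapses, and Abraham \cite{Abraham} and \cite{CF} in using Laver functions to anticipate later stages. The new feature is that all the Cohen sets are subsets of $\omega_1^V$, added with countable conditions, while a small forcing makes $\omega_1^V$ countable. They thus provide many reals, and yet they allow constructions of length $\omega$ in $V$. This yields a preservation theorem for the quotient of the term forcing which works at all levels of the iteration. At successors of singulars we build on the arguments of Magidor and Shelah \cite{MS}, Neeman \cite{Neeman}, and Hachtman and Sinapova \cite{HS}. Making one choice of $\aleph_1$ serve many singulars by a pigeonhole argument is an idea from \cite{GH}; a club shooting lets us do it for uncountably many.

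After the preliminaries, \S\ref{sstp} recalls the tree properties and \S\ref{pres} collects branch lemmas. A class of iterations is defined in \S\ref{iter} and analyzed in \S\ref{term} and \S\ref{more}. Successors of singular cardinals are treated in \S\ref{sing} and \S\ref{choice}. The main theorem is proved in \S\ref{final}.

\section{Preliminaries and Notation}

Forcing notions are preorders with a largest element $1$. Stronger conditions are smaller, and $p\equiv q$ means $p\leq q\leq p$. The \emph{cone} of $p$ is the set of its extensions. A forcing is \emph{$\kappa$-closed} (\emph{$\kappa$-directed closed}) if descending sequences (directed sets) of size less than $\kappa$ have lower bounds; $\sigma$-closed means $\aleph_1$-closed. We write $V[\bP]$ for an unspecified generic extension by $\bP$. If $\pi:\bQ\to\bP$ is a projection and $q$ forces a statement about the induced model $V[\bP]$, then $\pi(q)$ forces that statement as well.

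The \emph{term forcing} for a $\bP$-name $\dot\bQ$ consists of the names forced to be in $\dot\bQ$, with $\dot q\leq\dot r$ when $\force\dot q\leq\dot r$. We keep only the names of least rank in each equivalence class. Its product with $\bP$ projects to $\bP*\dot\bQ$, and it is $\kappa$-directed closed if $\dot\bQ$ is forced to be so.

A set $E$ of ordinals is \emph{Easton} if $|E\cap\delta|<\delta$ for all inaccessible $\delta$. A union of at most $\eta$ Easton sets of ordinals $\geq\eta$ is Easton. If $\kappa$ is Mahlo, an Easton support product of members of $V_\kappa$, indexed by ordinals below $\kappa$, is $\kappa$-Knaster.

For $X\in V$, let $\bA(X)$ be the poset of countable partial functions from $X$ to $2$, \emph{always computed in $V$}. In $V$ it is $\sigma$-closed, $(2^{\aleph_0})^+$-c.c., and $\kappa$-Knaster for every inaccessible $\kappa$. Cones and finite products of such posets have the same form.

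\begin{lemma}[Easton]\label{easton}
Let $\kappa>\omega$ be regular, $\bR$ be $\kappa$-c.c., and $\bT$ be $\kappa$-closed.
\begin{enumerate}
\item $\bR$ is $\kappa$-c.c.\ in $V[\bT]$. Every set of fewer than $\kappa$ ordinals in $V[\bR\times\bT]$ belongs to $V[\bR]$, and is covered by a set in $V$ of size less than $\kappa$.
\item Given fewer than $\kappa$ dense open sets $D_i\subseteq\bR\times\bT$, there are densely many $t\in\bT$ such that each $\{r;\ (r,t)\in D_i\}$ is dense in $\bR$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Laver \cite{Laver}]\label{laver}
If $\kappa$ is supercompact, there is $\ell:\kappa\to V_\kappa$ such that for all $x$ and $\Theta$ there is an elementary $j:V\to M$ with critical point $\kappa$, $j(\kappa)>\Theta$, ${}^{\Theta}M\subseteq M$ and $j(\ell)(\kappa)=x$.
\end{lemma}

A supercompact $\kappa$ is \emph{indestructible} if it stays supercompact after any $\kappa$-directed closed forcing. We use freely that an embedding $j$ lifts to a generic extension by $G$ as soon as $j[G]$ is contained in a generic filter over the target model.

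\section{The Strong and the Super Tree Properties}\label{sstp}

Let $\theta\geq\aleph_2$ be regular and $\lambda\geq\theta$.

\begin{definition}
A \emph{$(\theta,\lambda)$-tree} is a set $F$ of functions $f:x\to2$, $x\in[\lambda]^{<\theta}$, which is closed under restrictions and whose levels $\lev_x=\{f\in F;\ \dom(f)=x\}$ are nonempty and of size less than $\theta$. A \emph{cofinal branch} is a function $b:\lambda\to2$ with $b\restr x\in F$ for all $x\in[\lambda]^{<\theta}$.
\begin{enumerate}
\item $(\theta,\lambda)$-$\TP$ says that every such tree has a cofinal branch.
\item $(\theta,\lambda)$-$\ITP$ says that for every such tree and every choice of $D(x)\in\lev_x$, there is a cofinal branch $b$ such that $\{x;\ b\restr x=D(x)\}$ is stationary in $[\lambda]^{<\theta}$.
\end{enumerate}
The cardinal $\theta$ has the \emph{strong} (resp.\ \emph{super}) \emph{tree property} if (1) (resp.\ (2)) holds for all $\lambda\geq\theta$.
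\end{definition}

Most of our work concerns a one-cardinal version. By a \emph{$\theta$-tree} we mean a set $F\subseteq{}^{<\theta}2$, closed under initial segments, whose levels $F_\alpha=F\cap{}^\alpha2$ are nonempty and of size less than $\theta$. Its cofinal branches are viewed as functions $b:\theta\to2$.

\begin{definition}
$\IT(\theta)$ says that for every $\theta$-tree $F$ and every $d\in\prod_{\alpha<\theta}F_\alpha$, there is a cofinal branch $b$ with $b\restr\alpha=d(\alpha)$ for stationarily many $\alpha$.
\end{definition}

\section{The Preservation Theorems}\label{pres}

We quote three known facts. The first goes back to Silver, see \cite[Theorem 4.1]{Fontanella}. The others are due to Unger, see \cite[Lemma 2.4]{UngerSucc} and \cite[Lemma 6]{UngerFrag}.

\begin{lemma}\label{known}
\begin{enumerate}
\item If $\theta\leq2^{\aleph_0}$, no $\sigma$-closed forcing adds a cofinal branch to a $(\theta,\lambda)$-tree.
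\item If $\rho>\omega$ is regular, $\bR\times\bR$ is $\rho$-c.c.\ and $\cf(\theta)\geq\rho$, then $\bR$ adds no new $b:\theta\to2$ whose proper initial segments are all in $V$.
\item If $\aleph_1<\theta\leq2^{\aleph_0}$ is regular, $\bR$ is c.c.c.\ and $\bQ\in V$ is $\sigma$-closed in $V$, then forcing with $\bQ$ over $V[\bR]$ adds no cofinal branch to a $\theta$-tree of $V[\bR]$.
\end{enumerate}
\end{lemma}

The next reduction is used in a similar form in \cite{Adk2}.

\begin{lemma}\label{reduction}
If $\theta\leq2^{\aleph_0}$ and $\Col(\theta,\lambda)$ forces $\IT(\theta)$, then $(\theta,\lambda)$-$\ITP$ holds.
\end{lemma}

\begin{proof}
Let $F$ and $D$ be given. In the extension fix a bijection $\phi:\theta\to\lambda$. The functions $f\circ(\phi\restr\alpha)$, for $\alpha<\theta$ and $f\in\lev_{\phi[\alpha]}$, form a $\theta$-tree. So some $b:\lambda\to2$ satisfies $b\restr\phi[\alpha]=D(\phi[\alpha])$ for stationarily many $\alpha$. It is a cofinal branch of $F$, hence $b\in V$ by Lemma \ref{known}(1). Every club of $[\lambda]^{<\theta}$ in $V$ contains $\phi[\alpha]$ for a club of $\alpha$, so $b$ is as required.
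\end{proof}

We also need a version of \cite[Theorem 2.1]{MS} in which a bound on the size of a forcing is replaced by a chain condition.

\begin{theorem}[First Preservation Theorem]\label{first}
Let $\nu$ be singular of cofinality $\omega$ and $\theta=\nu^+$. Let $\rho<\nu$ be inaccessible, with $\eta^{<\rho}<\nu$ for all $\eta<\nu$. Suppose that $\bR$ is $\rho$-c.c., $\bQ$ is $\rho$-closed, and $F\in V[\bR]$ is a $\theta$-tree. Then forcing over $V[\bR]$ with $\bQ\times\bA(X)$ adds no cofinal branch to $F$.
\end{theorem}

\begin{proof}
In $V[\bR\times\bQ]$ we have $\cf(\theta)\geq\rho$ and $\bA(X)^2$ is $\rho$-c.c. By Lemma \ref{known}(2) it is enough to deal with $\bQ$. Passing to cones, suppose that $\bR\times\bQ$ forces $\dot b$ to be a cofinal branch outside $V[\bR]$. Say that $q\in\bQ$ \emph{fixes} $\alpha$ \emph{as} $\dot y$ if $\dot y$ is an $\bR$-name and $(1,q)\force\dot b\restr\alpha=\dot y$. By Lemma \ref{easton}(2), densely many $q$ fix a given $\alpha$.

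In $V[\bR]$, let $F^q$ be the tree of nodes that some extension of $q$ forces into $\dot b$. Each of its nodes has incomparable extensions in $F^q$, and extensions on all higher levels. For a club of $\delta<\theta$, every node of $F^q$ below level $\delta$ splits below $\delta$, and then $|F^q_\delta|\geq\cf(\delta)$. The sizes of the levels are nondecreasing, so some level has size $\nu$. By the chain condition, some $\alpha_q<\theta$ is forced to be such a level.

\begin{claim}
For $q\in\bQ$ and a cardinal $\eta\in[\rho,\nu)$ there are $\alpha<\theta$ and $q_i\leq q$, $i<\eta$, fixing $\alpha$ as names $\dot y_i$ that are forced to be pairwise distinct.
\end{claim}

\begin{proof}
By the chain condition, for each $q'$ there is a set $Y_{q'}\in V$ of at most $\eta$ extensions of $q'$ which, in every $V[\bR]$, decide at least $\eta$ different values of $\dot b\restr\alpha_{q'}$. Take $Q\subseteq\bQ$ of size less than $\nu$ which contains $q$, includes $Y_{q'}$ for all $q'\in Q$, and contains lower bounds for its descending sequences of length less than $\rho$. Let $\alpha=\sup_{q'\in Q}\alpha_{q'}$.

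Suppose $\dot y_h$ is defined for $h<i$. Given $r\in\bR$ and $q'\in Q$, some $r'\leq r$ and $q''\in Y_{q'}$ force that $\dot b\restr\alpha_{q'}$ differs from $\dot y_h\restr\alpha_{q'}$ for all $h<i$. Starting from $q$, we repeat this along a descending sequence in $Q$, choosing pairwise incompatible conditions $r'$. After fewer than $\rho$ steps these form a maximal antichain. Let $q_i$ be a lower bound of the sequence that fixes $\alpha$.
\end{proof}

Let $\langle\eta_n;\ n<\omega\rangle$ be cofinal in $\nu$. Iterating the claim gives a tree of conditions of height $\omega$ which is $\eta_n$-branching on level $n$. Let $\alpha<\theta$ bound the $\nu$ many ordinals used. Each $f\in\prod_n\eta_n$ has a lower bound fixing $\alpha$ as some $\dot y_f$, and these names are forced to be distinct members of $F_\alpha$. This is impossible, as $|\prod_n\eta_n|\geq\theta$.
\end{proof}

\section{The Iteration}\label{iter}

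Our iterations begin with a small forcing that decides which cardinal becomes $\aleph_1$. We first isolate what is needed from it.

\begin{definition}\label{selective}
Let $\theta>\omega$ be regular. A poset is \emph{$\theta$-selective} if for every condition $l$ there are a stationary $S\subseteq\theta$ and conditions $e_\alpha\leq l$, $\alpha\in S$, with the following property. If $S'\subseteq S$ is stationary and $l_\alpha\leq e_\alpha$ for $\alpha\in S'$, then the $l_\alpha$ are pairwise compatible on a stationary subset of $S'$.
\end{definition}

\begin{lemma}\label{bounding}
In this situation, if $\dot\eta$ names an ordinal below $\theta$, then $e_\alpha\force\dot\eta<\alpha$ for all but nonstationarily many $\alpha\in S$. In particular $\theta$ remains regular.
\end{lemma}

\begin{proof}
Otherwise, for stationarily many $\alpha$ some $l_\alpha\leq e_\alpha$ forces $\dot\eta=\eta_\alpha\geq\alpha$. On a club the $\eta_\alpha$ are distinct, so the $l_\alpha$ are incompatible. The last assertion follows by intersecting fewer than $\theta$ clubs.
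\end{proof}

\begin{definition}
Let $\mu$ be a singular strong limit cardinal of cofinality $\omega$. A \emph{$\mu$-base} is a poset $\bL=\bL^0*\dot\bL^1$ such that $\bL^0$ is $\mu^+$-directed closed and, in $V[\bL^0]$:
\begin{enumerate}
\item $\bL^1$ makes $\mu$ countable;
\item $\bL^1$ is $\mu^+$-selective in every $\sigma$-closed extension where $(\mu^+)^V$ is regular.
\end{enumerate}
\end{definition}

\begin{lemma}\label{basecc}
A $\mu$-base forces that $\aleph_1=(\mu^+)^V$ and that every $\bA(X)$ is c.c.c.
\end{lemma}

\begin{proof}
The first part follows from Lemma \ref{bounding}. Given an $\bL^1$-name for an antichain $\langle\dot a_\alpha;\ \alpha<\mu^+\rangle$, choose $l_\alpha\leq e_\alpha$ deciding $\dot a_\alpha$. Selectivity gives an antichain of size $\mu^+$ in $V[\bL^0]$, where $\bA(X)$ is still $(2^{\aleph_0})^+$-c.c.\ and $2^{\aleph_0}<\mu$.
\end{proof}

Let $X_\beta=\{\xi<\beta;\ \xi\text{ is a successor ordinal}\}\times\omega_1^V$.

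\begin{definition}
Let $\bL$ be a $\mu$-base and $|\bL|\leq\gamma_0<\Lambda$. A \emph{mixed iteration} $\bP=\bP_\Lambda$ over $\bL$ is given by posets $\bP_\beta$, $\beta\leq\Lambda$, and $\bP_\gamma$-names $\dot\bQ_\gamma$, $\gamma_0\leq\gamma<\Lambda$, for posets in which countable directed sets have lower bounds. A condition of $\bP_\beta$ is a triple $p=(l,a,t)\in V$, where
\begin{enumerate}
\item $l\in\bL$ and $a\in\bA(X_\beta)$;
\item $t$ is a function on an Easton subset of $[\gamma_0,\beta)$, and $t(\gamma)$ belongs to the term forcing $\bT_\gamma$ for $\dot\bQ_\gamma$ over $\bP_\gamma$.
\end{enumerate}
We put $p(\gamma)=t(\gamma)$, read as $1$ outside $\dom(t)$, and $p\restr\gamma=(l,a\restr X_\gamma,t\restr\gamma)$. For $p'=(l',a',t')$ we let $p'\leq p$ if $l'\leq l$, $a'\leq a$, and $p'\restr\gamma\force_{\bP_\gamma}p'(\gamma)\leq p(\gamma)$ for all $\gamma$.
\end{definition}

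Each $\bP_\gamma$ is a complete subposet of $\bP$, and we write $G_\gamma$ for the part of a generic $G$ that lies in it. For limit $\gamma$, $\bP_{\gamma+1}$ is equivalent to $\bP_\gamma*\dot\bQ_\gamma$. A cone in a $\mu$-base is a $\mu$-base, so working below some $l\in\bL$ gives a mixed iteration again.

\begin{definition}
A Mahlo cardinal $\kappa\in(\gamma_0,\Lambda]$ is a \emph{cut} of $\bP$ if $\bL\in V_\kappa$, $\dot\bQ_\gamma\in V_\kappa$ for all $\gamma<\kappa$, and $\dot\bQ_\gamma$ is forced to be $\kappa$-directed closed for all $\gamma\geq\kappa$.
\end{definition}

\section{The Term Forcing}\label{term}

Fix a mixed iteration $\bP$ over a $\mu$-base. Let $\bA=\bA(X_\Lambda)$, and let $\bT$ be the Easton product of the $\bT_\gamma$, with factors $\bT_{<\delta}$ and $\bT_{\geq\delta}$. Since $\mu$ is countable in $V[\bL]$, the poset $\bT$ is $\mu^+$-directed closed in $V$.

We consider further orders on the conditions of $\bP$. The first is the product order $\leq_*$ of
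\[\bP^*=\bL\times\bA\times\bT.\]
For $\delta\leq\Lambda$, the poset $\bP^\delta$ has the order $\leq_\delta$ defined like that of $\bP$, except that we require
\[p'\restr\min(\gamma,\delta)\force_{\bP_\gamma}p'(\gamma)\leq p(\gamma).\]
Thus $\bP^\Lambda=\bP$, and $\leq_\delta$ agrees with $\leq$ on $\bP_\delta$.

\begin{lemma}\label{mixing}
If $q\leq_\delta p$, there is $q'\leq_*p$ which is equivalent to $q$ in $\bP^\delta$. It has the same first two coordinates as $q$, and $q'(\gamma)=q(\gamma)$ whenever $q(\gamma)\leq p(\gamma)$ in $\bT_\gamma$. Hence the identity gives projections $\bP^*\to\bP^\delta\to\bP^\epsilon$ for $\delta\leq\epsilon$.
\end{lemma}

\begin{proof}
Let $q'(\gamma)$ name $q(\gamma)$ if $q(\gamma)\leq p(\gamma)$, and $p(\gamma)$ otherwise. Then $q\restr\min(\gamma,\delta)$ forces $q'(\gamma)=q(\gamma)$, and the equivalence follows by induction on $\gamma$.
\end{proof}

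We write $G^*$, $G^\delta$, $G$ for generic filters that correspond under these projections.

\begin{lemma}\label{cuts}
If $\kappa$ is a cut, then $\bP_\kappa\subseteq V_\kappa$, the poset $\bL\times\bA\times\bT_{<\kappa}$ is $\kappa$-Knaster, and $\bT_{\geq\kappa}$ is $\kappa$-directed closed. Every set of fewer than $\kappa$ ordinals in $V[G^*]$ is covered by such a set in $V$. So cuts, and successors of singular limits of cuts, remain regular in $V[G^*]$.
\end{lemma}

\begin{proof}
Use the facts on Easton products and Lemma \ref{easton}. If $\nu$ is a singular limit of cuts and $\nu^+$ were collapsed, its cofinality would drop below some cut less than $\nu$, against the covering.
\end{proof}

In $V[G_\delta]$, let $\bT^\delta$ be the set $\bT_{\geq\delta}$ ordered as follows: $t'\leq t$ if for each $\gamma$ some $p\in G_\delta$ forces, in $\bP_\gamma$, that $t'(\gamma)\leq t(\gamma)$. Comparing the definitions, $\bP^\delta$ embeds densely in
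\[\bP_\delta*\bigl(\bA(X_\Lambda\setminus X_\delta)\times\dot\bT^\delta\bigr).\]

\begin{lemma}\label{closure}
Let $\delta\leq\epsilon$, and suppose $\dot\bQ_\gamma$ is forced to be $\rho$-directed closed for all $\gamma\geq\epsilon$. In $V[G_\delta]$, let $D\subseteq\bT_{\geq\epsilon}$ be directed in $\bT^\delta$ and of size less than $\rho$. If $D$ is covered by a set of size at most $\epsilon$ in $V$, then $D$ has a lower bound. In particular $\bT^0$ is $\sigma$-closed, and $\bT^\kappa$ is $\kappa$-directed closed for every cut $\kappa$.
\end{lemma}

\begin{proof}
Let $Y\subseteq\bT_{\geq\epsilon}$ be the cover and $\dot D$ a name for $D$. The union of the domains of the members of $Y$ is Easton. For $\gamma$ in it, let $t(\gamma)$ name a lower bound of $\{t'(\gamma);\ t'\in\dot D\}$, if there is one. Then $t$ is a lower bound of $D$. For the last assertion, use $|\bL|\leq\gamma_0$ and the $\kappa$-c.c.\ of $\bP_\kappa$.
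\end{proof}

\begin{lemma}\label{ccc}
In $V[G]$ we have $\aleph_1=(\mu^+)^V$, every $\bA(X)$ is c.c.c., and all reals belong to $V[\bL\times\bA]$. If $\kappa$ is a cut, then $2^{\aleph_0}\geq\kappa$ in $V[G_\kappa]$.
\end{lemma}

\begin{proof}
In $V[\bL]$ the poset $\bA\times\bA(X)$ is c.c.c.\ and $\bT^0$ is $\sigma$-closed. Lemma \ref{easton} gives the first assertions in $V[G^0]$, hence in $V[G]$. The last one holds because $\bP_\kappa$ adds $\kappa$ subsets to the countable ordinal $\omega_1^V$.
\end{proof}

\section{More Preservation Results}\label{more}

We now show that passing from $\bP$ to the term forcing adds no branches. The following theorem is the reason for our choice of Cohen sets.

\begin{theorem}[Second Preservation Theorem]\label{second}
Let $\langle\kappa_m;\ m<\omega\rangle$ be a sequence of cuts, either constant or strictly increasing. Let $\theta=\kappa_0$ in the first case and $\theta=(\sup_m\kappa_m)^+$ in the second. If $F\in V[G]$ is a $\theta$-tree and $b$ is a cofinal branch that belongs to $V[G^{\kappa_m}]$ for every $m$, then $b\in V[G]$.
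\end{theorem}

\begin{proof}
Write conditions as $(l,w,t)$, with $w\in\bA\times\bT_{<\kappa_0}$ and $t\in\bT_{\geq\kappa_0}$. The coordinates $w$ and $t$ carry the product orders, which are $\sigma$-closed in $V$. Unless stated otherwise, $\force$ refers to $\bP^{\kappa_0}$. Suppose $p=(\bar l,\bar w,\bar t)$ forces that $\dot b$ and the $\bP$-name $\dot F$ are a counterexample. By Lemma \ref{easton}(2), after strengthening $\bar t$ we may assume the following for every $m$: for densely many $(l,w)\leq(\bar l,\bar w)$, the condition $(l,w,\bar t)$ forces $\dot b$ to be equal to some $\bP^{\kappa_m}$-name.

\begin{claim}\label{invariance}
Let $p\in G^{\kappa_0}$. If $q\leq_*p$, $q\force\dot b(\xi)=i$, and $q\in G^{\kappa_m}$ for some $m$, then $b(\xi)=i$.
\end{claim}

\begin{proof}
Let $q=(l,w,t)$, so $(l,w,1)\in G^{\kappa_0}$. By genericity there are $(l',w')\leq(l,w)$ and a $\bP^{\kappa_m}$-name $\dot b'$ such that $(l',w',\bar t)$ is in $G^{\kappa_0}$ and forces $\dot b=\dot b'$. Then $(l',w',t)$ forces $\dot b'(\xi)=i$, so it also forces this in $\bP^{\kappa_m}$, and it belongs to $G^{\kappa_m}$.
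\end{proof}

An \emph{$l$-fork below $(w,t)$} consists of $w'\leq w$, $t^0,t^1\leq t$ and $\xi<\theta$ such that
\[(l,w',t^0)\equiv(l,w',t^1)\text{ in }\bP,\qquad(l,w',t^i)\force\dot b(\xi)=i\quad(i=0,1).\]
It remains a fork if $w'$ is strengthened.

\begin{claim}\label{forks}
There is $(l,w,t)\leq_*p$ such that there is an $l$-fork below every extension of $(w,t)$.
\end{claim}

\begin{proof}
Otherwise, for each $l\leq\bar l$, the set $D_l$ of pairs with no $l$-fork below them is dense open below $(\bar w,\bar t)$. As $|\bL|<\kappa_0$, Lemma \ref{easton}(2) gives $t^*\leq\bar t$ such that each $\{w;\ (w,t^*)\in D_l\}$ is dense below $\bar w$. Then there is no $l$-fork below $(\bar w,t^*)$ for any $l\leq\bar l$, since we could strengthen its $w'$ into this dense set.

Take $G^{\kappa_0}$ containing $p^*=(\bar l,\bar w,t^*)$. For each $\xi$, some $q\leq_*p^*$ in $G$ forces the true value of $b(\xi)$. Since $b\notin V[G]$, there must be $\xi$ and $q_0,q_1\leq_*p^*$ in $G$ with $q_i\force\dot b(\xi)=i$. Applying Lemma \ref{mixing} to a common extension in $\bP$, we get $q_i'\leq_*q_i$ which are equivalent in $\bP$ and have the same components in $\bL$ and $\bA$. Replacing the $w$-coordinate of $q_1'$ by that of $q_0'$ does not change its equivalence class in $\bP^{\kappa_0}$. This produces a fork below $(\bar w,t^*)$, a contradiction.
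\end{proof}

Working in $V$ below the condition given by Claim \ref{forks}, we define $p_s=(l,w_{|s|},t_s)$ and $\xi_s$, for $s\in{}^{<\omega}2$, so that
\begin{enumerate}
\item $p_{s^\frown i}\leq_*p_s$ and $p_{s^\frown i}\force\dot b(\xi_s)=i$;
\item $p_s\equiv p_{s'}$ in $\bP$ whenever $|s|=|s'|$.
\end{enumerate}
To pass to the next level, we treat the nodes of the current level one at a time. At each node we take an $l$-fork $(w',t^0,t^1,\xi)$. We then use Lemma \ref{mixing} to strengthen the term $t'$ of every other current leaf so that $(l,w',t')\equiv(l,w',t^0)$ in $\bP$.

Let $q$ be a $\leq_*$-lower bound, with first coordinate $l$, of the conditions on the leftmost branch. By (2), $q\leq p_s$ in $\bP$ for \emph{all} $s$. Fix $\alpha<\theta$ above all the $\xi_s$. We show that $q$ forces $|F_\alpha|\geq\theta$ in $\bP$, which is the desired contradiction.

Let $c\in V[\bL]$ be an increasing cofinal map from $\omega$ to $\omega_1^V$, and let $A:X_\Lambda\to2$ be the generic function added by $\bA$. For $\phi\in(\prod_m\kappa_m)^V$ define a real by
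\[r_\phi(m)=A(\phi(m)+1,c(m)).\]
Note that $r_\phi\restr m$ has a $\bP_{\kappa_m}$-name. A condition of $\bA$ mentions only boundedly many second coordinates, so by density $r_\phi\neq r_\psi$ whenever $\phi$ and $\psi$ differ infinitely often. In both cases of the theorem there are $\theta$ functions that pairwise differ infinitely often. So it suffices to prove the following, because nodes obtained from distinct reals are distinct.

\begin{claim}
For $r=r_\phi$, the condition $q$ forces in $\bP$ that some $y\in F_\alpha$ satisfies $y(\xi_{r\restr m})=r(m)$ for all $m$.
\end{claim}

\begin{proof}
Let $q'\leq q$ in $\bP$. For $\gamma\geq\kappa_0$, the conditions $p_{r\restr m}(\gamma)$ with $\kappa_m\leq\gamma$ form a descending sequence in $\bQ_\gamma$, and this sequence belongs to $V[G_\gamma]$. Let $q''(\gamma)$ name a lower bound for it, equal to $q'(\gamma)$ whenever $q'(\gamma)$ is one. Let $q''$ agree with $q'$ in all other coordinates. Its domain can be taken to be a countable union of Easton sets. Since $q'\leq p_s$ for all $s$, we have $q''\equiv q'$ in $\bP$.

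Let $G^{\kappa_0}$ contain $q''$; it then contains $p$. Given $m$, let $s=r\restr m$, and take $q'''\leq_{\kappa_0}q''$ in $G^{\kappa_0}$ such that $q'''\restr\kappa_m$ decides $r\restr m$. Then $q'''\leq_{\kappa_m}p_s$. Indeed, below $\kappa_m$ this holds because $q'''\leq p_s$ in $\bP$, and from $\kappa_m$ on it holds by the definition of $q''$. So $p_{r\restr m}\in G^{\kappa_m}$ for all $m$. By Claim \ref{invariance}, $y=b\restr\alpha$ is as required.

The existence of $y$ is a statement about $V[G]$. Hence $q''$ forces it in $\bP$, and so does $q'$.
\end{proof}

This proves the theorem.
\end{proof}

At the successor of a singular cardinal we can go all the way up to $\bP^*$.

\begin{theorem}[Third Preservation Theorem]\label{third}
Let $\kappa_0<\kappa_1<\dots$ be cuts and $\theta=(\sup_m\kappa_m)^+$. If $F\in V[G]$ is a $\theta$-tree, every cofinal branch $b\in V[G^*]$ of $F$ belongs to $V[G]$.
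\end{theorem}

\begin{proof}
By Theorem \ref{second}, it is enough to fix $\kappa=\kappa_m$ and show that $b\in V[G^\kappa]$. Let $\rho=\kappa_{m+1}$. Write $\bP^*=\bR\times\bU$ with $\bU=\bT_{\geq\rho}$, and $G^*=G_\bR\times G_\bU$.

For $r\in\bP_\kappa$, let $\bU_r$ be the set $\bU$ with $t'\leq t$ when $r$ forces $t'(\gamma)\leq t(\gamma)$ for all $\gamma$. Define $\bU_{\neg r}$ in the same way from the Boolean complement of $r$. Both posets are $\rho$-closed. By mixing names, the diagonal map $\bU\to\bU_r\times\bU_{\neg r}$ is a dense embedding. Let $H_r\subseteq\bR\times\bU_r$ be the filter induced by $G^*$. If $r\in G_\kappa$, then $G$ is generated by the $(u,t)\in H_r$ with $u\restr\kappa\leq r$, so $F\in V[H_r]$. Theorem \ref{first}, applied in $V[\bU_r]$ to $\bR$ and $\bU_{\neg r}$, then gives $b\in V[H_r]$.

Fix a name $\dot b$ for $b$. There are only $\kappa<\rho$ conditions $r$. By Lemma \ref{easton}(2) and genericity, there is $t^*\in G_\bU$ with the following property: for each $r\in G_\kappa$, some $(u,t^*)\in G^*$ forces $\dot b$ to be equal to an $\bR\times\bU_r$-name.

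\begin{claim}\label{reading}
Suppose $(u,t)\in G^\kappa$, $u\in G_\bR$ and $t\leq t^*$. If $\dot y$ is a $\bP$-name and $(u,t)\force_{\bP^*}\dot y\subseteq\dot b$, then $\dot y^G\subseteq b$.
\end{claim}

\begin{proof}
Take $(u_1,t_1)\in G^*$ with $(u_1,t_1)\leq_\kappa(u,t)$, and let $r=u_1\restr\kappa$. Then $t_1\leq t$ in $\bU_r$. Choose $u_2\leq u,u_1$ in $G_\bR$ such that $(u_2,t^*)$ forces $\dot b=\dot b'$ for an $\bR\times\bU_r$-name $\dot b'$. Now $(u_2,t)$ forces $\dot y\subseteq\dot b'$, which below $u_2$ is a statement about $V[H_r]$. As $(u_2,t)\in H_r$, the statement is true.
\end{proof}

For each $\alpha<\theta$, some $(u_\alpha,t_\alpha)\in G^*$ with $t_\alpha\leq t^*$ forces $\dot b\restr\alpha$ to be equal to a $\bP$-name. Since $\theta$ is regular in $V[G^*]$ and $|\bP_\rho|=\rho$, there is $u^*$ with $u_\alpha\restr\rho=u^*$ for unboundedly many $\alpha$. If $(u,t)\in G^\kappa$ and $u\restr\rho=u^*$, then $u\in G_\bR$, because the rest of $u$ is a condition of $\bA$. By Claim \ref{reading}, $b$ is the union of all $\dot y^G$ such that some $(u,t)\in G^\kappa$ with $u\restr\rho=u^*$ and $t\leq t^*$ forces $\dot y\subseteq\dot b$ in $\bP^*$. This defines $b$ in $V[G^\kappa]$.
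\end{proof}

\section{Successors of Singular Cardinals}\label{sing}

As in \cite{Neeman} and \cite{HS}, the cardinal to be collapsed to $\omega$ is found by contradiction. It will be essential that a single choice works for all iterations.

\begin{theorem}\label{singular}
Let $\kappa_0<\kappa_1<\dots$ be indestructibly supercompact, $\nu=\sup_n\kappa_n$ and $\theta=\nu^+$. There is a singular strong limit $\mu<\kappa_0$ of cofinality $\omega$ such that every mixed iteration over a $\mu$-base which has all the $\kappa_n$ as cuts forces $\IT(\theta)$.
\end{theorem}

\begin{proof}
Let $Z$ be the set of singular strong limit cardinals of cofinality $\omega$ below $\kappa_0$. Suppose that for every $\mu\in Z$ there are such an iteration and a condition $p_\mu$ forcing that $(\dot F_\mu,\dot d_\mu)$ is a counterexample to $\IT(\theta)$.

\subsection*{Part 1: a common model}
The cone of $p_\mu$ in the corresponding $\bP^*$ is a product $\bR_\mu\times\bA_\mu\times\bU_\mu$. Here $\bA_\mu$ is the Cohen part, $\bU_\mu$ consists of the terms at coordinates $\geq\kappa_0$, and
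\[\bR_\mu=\bK_\mu*\dot\bL_\mu\subseteq V_{\kappa_0},\]
where $\bK_\mu$ is a cone in $\bL^0\times\bT_{<\kappa_0}$ and $\dot\bL_\mu$ is a cone in $\dot\bL^1$. Note that $\bK_\mu$ is $\mu^+$-directed closed.

Let $\bU$ be the full support product of the $\bU_\mu$. For every $n$ we have $\bU=\bU_{<\kappa_n}\times\bU_{\geq\kappa_n}$, where the first factor is an Easton product of members of $V_{\kappa_n}$ and the second is $\kappa_n$-directed closed. Choose $X$ such that every $\bA_\mu$ is a factor of $\bA(X)$, and let $W=V[G_\bU][A]$ be an extension by $\bU\times\bA(X)$. As in Lemma \ref{cuts}, the $\kappa_n$ and $\theta$ are preserved. We view $\dot F_\mu$ and $\dot d_\mu$ as $\bR_\mu$-names in $W$. In $W$:
\begin{enumerate}
\item[(a)] $\bR_\mu$ forces that every cofinal branch $b$ of $\dot F_\mu$ satisfies $b\restr\alpha\neq\dot d_\mu(\alpha)$ on a club;
\item[(b)] $\bK_\mu$ forces that $\dot\bL_\mu$ is $\mu^+$-selective.
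\end{enumerate}
For (a), Theorem \ref{first}, applied in $V[\bU_\mu]$ with $\rho=\kappa_0$, shows that $b$ lies in the extension by $\bR_\mu\times\bA_\mu\times\bU_\mu$. By Theorem \ref{third} it then lies in the extension by the iteration itself. For (b), the model $W[\bK_\mu]$ is a $\sigma$-closed extension of $V[\bL^0]$, and $\mu^+$ is regular there by Lemma \ref{easton}.

Fix in $W$ names $\dot y_\mu(\alpha,\xi)$, $\xi<\nu$, enumerating level $\alpha$ of $\dot F_\mu$, possibly with repetitions.

\subsection*{Part 2: bounding the width}
In $V[G_\bU]$, let $j:V[G_\bU]\to M$ witness that $\kappa_0$ is $\theta$-supercompact. Then $\nu\in j(Z)$. We write $\bR_\nu$, $\bK_\nu$, $\dot y_\nu$, etc.\ for the $\nu$-th entries of the $j$-images of the corresponding sequences. The poset $\bK_\nu$ is $\theta$-directed closed in $M$, hence in $V[G_\bU]$. So its term forcing $\bU'$ over $\bU$, for a suitable name, is $\theta$-directed closed in $V$.

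Force over $W$ with $\bU'$ and with the missing coordinates of $j(\bA(X))$, and call the result $W_1$. In $W_1$ the embedding lifts to $j:W\to M_1$, and there is a filter $K\subseteq\bK_\nu$ generic over $M_1$.

Work in $M_1[K]$. By (b), $\bL_\nu$ is $\theta$-selective; fix $S$ and $e_\alpha$ as in Definition \ref{selective}. Let $\delta=\sup j[\theta]<j(\theta)$. For $\alpha\in S$ choose $l_\alpha\leq e_\alpha$ and $\xi_\alpha<j(\nu)$ with
\begin{equation}\label{node}
l_\alpha\force\dot d_\nu(\delta)\restr j(\alpha)=\dot y_\nu(j(\alpha),\xi_\alpha).
\end{equation}
There are $n$ and a set $I\subseteq S$, stationary in $M_1[K]$, such that for $\alpha\in I$ we have $\xi_\alpha<j(\kappa_n)$ and the $l_\alpha$ are pairwise compatible.

Let $\Sigma$ be the set of all $(\mu,r,\xi,\zeta)$ with $\mu\in Z$, $r\in\bR_\mu$ and $\xi,\zeta<\kappa_n$. In $W$ define, for $\alpha<\beta<\theta$,
\[\Gamma_{\alpha\beta}=\{(\mu,r,\xi,\zeta)\in\Sigma;\ r\force\dot y_\mu(\alpha,\xi)\subseteq\dot y_\mu(\beta,\zeta)\}.\]
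In $W_1$, for $\alpha\in I$, let $\mathcal F_\alpha$ be the family of all $Y\in\mathcal P(\Sigma)^W$ such that
\[(\nu,r,\xi_\alpha,\zeta)\in j(Y)\quad\text{for some $\zeta$ and some $r=(x,\dot l)$ with $x\in K$, $\dot l^K\leq l_\alpha$.}\]
This family is upward closed in $\mathcal P(\Sigma)^W$. By \eqref{node} and the compatibility of $l_\alpha$ and $l_\beta$, we have $\Gamma_{\alpha\beta}\in\mathcal F_\alpha$ whenever $\alpha<\beta$ are in $I$.

\subsection*{Part 3: a small family of branches}
Let $\rho=\kappa_{n+1}$ and $\kappa=\kappa_{n+2}$. By indestructibility, there is an embedding $k$ witnessing that $\kappa$ is $\theta$-supercompact in $V[\bU_{\geq\kappa}\times\bU']$. We have $k(\bU_{<\kappa})\cong\bU_{<\kappa}\times\bQ$, where $\bQ$ is $\rho$-closed. Force over $W_1$ with $\bQ$ and with the missing coordinates of the $k$-image of the Cohen part of $W_1$. In the resulting model $W_2$, the embedding $k$ lifts to $W_1$.

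The model $W_2$ is an extension of $V$ by the $\rho$-closed forcing $(\bU_{\geq\rho}\times\bU')*\dot\bQ$ and by a $\rho$-c.c.\ forcing $\bU_{<\rho}\times\bA(X')$. So in $W_2$ we have $\cf(\theta)\geq\rho$, and every subset of $W$ of size less than $\rho$ is covered by such a set in $W$. Moreover, by Theorem \ref{first} applied in $V[\bU_{\geq\rho}]$, every cofinal branch of $F_\mu$ in $W_2[\bR_\mu]$ belongs to $W[\bR_\mu]$.

Note that $k$ fixes $\Sigma$, its elements and its subsets. Pick $\beta^*\in k(I)$ above $\sup k[\theta]$, and put
\[\Gamma^*_\alpha=k(\Gamma)_{k(\alpha)\beta^*}\subseteq\Sigma.\]
By elementarity, $\Gamma_\alpha^*\in k(\mathcal F_\alpha)$ for $\alpha\in I$. Call $s\in\Sigma$ \emph{cofinal} if $s\in\Gamma^*_\alpha$ for unboundedly many $\alpha<\theta$. Since $|\Sigma|<\rho$, there is $\alpha_0<\theta$ such that all members of $\Gamma^*_\alpha$ are cofinal when $\alpha\geq\alpha_0$.

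Let $s=(\mu,r,\xi,\zeta)$ be cofinal. If $\alpha<\alpha'$ and $s\in\Gamma^*_\alpha\cap\Gamma^*_{\alpha'}$, then $(\mu,r,\xi,\xi)\in k(\Gamma_{\alpha\alpha'})=\Gamma_{\alpha\alpha'}$, because two initial segments of one node are comparable. So $r$ forces over $W_2$ that
\[\dot b_s=\bigcup\{\dot y_\mu(\alpha,\xi);\ s\in\Gamma^*_\alpha\}\]
is a cofinal branch of $\dot F_\mu$. This branch lies in $W[\bR_\mu]$, so $r$ forces it to be the value of one of at most $\kappa_0$ names from $W$.

Cover all these names, for all cofinal $s$, by a set in $W$ of size less than $\rho$. We obtain in $W$ a sequence $\langle\dot{\mathcal B}_\mu;\ \mu\in Z\rangle$, where $\dot{\mathcal B}_\mu$ names a set of fewer than $\rho$ cofinal branches of $\dot F_\mu$, such that $r\force\dot b_s\in\dot{\mathcal B}_\mu$ for every cofinal $s=(\mu,r,\xi,\zeta)$. In $W$ let
\[Y_\alpha=\{(\mu,r,\xi,\zeta)\in\Sigma;\ r\force\text{some member of $\dot{\mathcal B}_\mu$ extends }\dot y_\mu(\alpha,\xi)\}.\]
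For $\alpha\in I\setminus\alpha_0$ we have $\Gamma^*_\alpha\subseteq Y_\alpha=k(Y_\alpha)$. Hence $k(Y_\alpha)\in k(\mathcal F_\alpha)$, that is,
\begin{equation}\label{large}
Y_\alpha\in\mathcal F_\alpha\quad\text{for all }\alpha\in I\setminus\alpha_0.
\end{equation}

\subsection*{Part 4: the contradiction}
The posets $\bR_\mu$ and the set $Z$ have size at most $\kappa_0$. So by (a) there are a club $E\subseteq\theta$ in $W$ and $\alpha_1<\theta$ such that every $\bR_\mu$ forces the following: no member of $\dot{\mathcal B}_\mu$ extends $\dot d_\mu(\alpha)$ for $\alpha\in E$, and distinct members of $\dot{\mathcal B}_\mu$ differ below $\alpha_1$.

Since $\delta\in j(E)$, it is forced that no member of $\dot{\mathcal B}_\nu$ extends $\dot d_\nu(\delta)$, and that at most one extends $\dot d_\nu(\delta)\restr j(\alpha_1)$. So in $M_1[K]$ there is an $\bL_\nu$-name $\dot\eta$ for an ordinal below $\theta$ such that no member of $\dot{\mathcal B}_\nu$ extends $\dot d_\nu(\delta)\restr j(\dot\eta)$. By Lemma \ref{bounding}, some $\alpha\in I\setminus\alpha_0$ satisfies $e_\alpha\force\dot\eta<\alpha$. But by \eqref{node} and \eqref{large}, an extension of $l_\alpha$ forces that a member of $\dot{\mathcal B}_\nu$ extends $\dot d_\nu(\delta)\restr j(\alpha)$. This contradiction completes the proof.
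\end{proof}

\section{Choosing the Base}\label{choice}

From now on, $\Lambda$ is the least inaccessible limit of supercompact cardinals, and $\langle\chi_\beta;\ \beta<\Lambda\rangle$ enumerates the supercompact cardinals below it. The limit points of this sequence below $\Lambda$ are singular. An Easton iteration of Laver's preparations makes all the $\chi_\beta$ indestructible and keeps $\Lambda$ inaccessible (see \cite{Laver,Apter}). We take the resulting model as $V$.

A \emph{ladder} is a set of nonzero ordinals of order type $\omega$. A ladder $L\subseteq\Lambda$ of $V$ is \emph{$\mu$-good} if $\mu$ satisfies the conclusion of Theorem \ref{singular} for the increasing enumeration of $\{\chi_0\}\cup\{\chi_\beta;\ \beta\in L\}$. Every ladder in $\Lambda$ is $\mu$-good for some $\mu<\chi_0$.

\begin{proposition}\label{base}
There are $\mu$ and a $\mu$-base $\bL\in V_{\chi_0}$ which adds a bounded set $C\subseteq\Lambda\setminus\{0\}$ of order type $\omega_1^{V[\bL]}$, such that every proper initial segment of $C$ of limit type has a $\mu$-good ladder as a cofinal subset.
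\end{proposition}

\begin{proof}
A family of ladders in a regular $\sigma>\omega$ \emph{guesses clubs} if every club of $\sigma$ includes one of its members. For some $\mu<\chi_0$ the family $\mathcal G$ of $\mu$-good ladders guesses clubs in $\Lambda$. Otherwise, the intersection of $\chi_0$ many clubs would include no ladder at all.

Let $j:V\to M$ witness that $\chi_0$ is $\Lambda$-supercompact. Then $j\restr\Lambda\in M$, and $j[L]=j(L)\in j(\mathcal G)$ for $L\in\mathcal G$. By elementarity there are an inaccessible $\sigma\in(\mu,\chi_0)$ and an increasing $h:\sigma\to\Lambda$ such that
\[\mathcal G'=\{L\subseteq\sigma;\ L\text{ is a ladder and }h[L]\in\mathcal G\}\]
guesses clubs in $\sigma$.

Let $\bL^0$ consist of the closed bounded subsets of $\sigma$ of size at most $\mu$, ordered by end extension. It is $\mu^+$-directed closed and adds a club $D\subseteq\sigma$ of order type $\mu^+$.

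\begin{claim}
For each $\beta<\sigma$, the set $\{\sup L;\ L\in\mathcal G',\ L\subseteq D\setminus\beta\}$ is stationary in $\sigma$ in $V[\bL^0]$.
\end{claim}

\begin{proof}
Let $c\in\bL^0$ and let $\dot E$ name a club. As $\sigma$ is inaccessible, there is a club of $\delta>\beta,\sup c$ with the following property: for all $\eta<\delta$, every condition bounded in $\delta$ has an extension bounded in $\delta$ that forces an ordinal from $(\eta,\delta)$ into $\dot E$. Take $L=\{\delta_0<\delta_1<\dots\}\in\mathcal G'$ inside this club. Starting from $c$, alternately add $\delta_m$ on top, and extend below $\delta_{m+1}$ so as to force an ordinal from $(\delta_m,\delta_{m+1})$ into $\dot E$. A lower bound forces $L\subseteq D$ and $\sup L\in\dot E$.
\end{proof}

In $V[\bL^0]$, let $g:\mu^+\to D$ be the increasing enumeration, and let $\mathcal L$ be the set of ladders $L\subseteq\mu^+$ with $g[L]\in\mathcal G'$. For each $\beta<\mu^+$, the set
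\[S_\beta=\{\sup L;\ L\in\mathcal L,\ \min L>\beta\}\]
is stationary. We use a variant of Baumgartner's forcing for adding a club with finite conditions \cite{Baumgartner}. A condition of $\bB$ is a pair $(u,v)$, where $u\subseteq\mathcal L$ is finite and $v$ is a finite set of bounded open intervals of $\mu^+$ disjoint from $\bigcup u$. The order is reverse inclusion in both coordinates. Let $\bL^1=\Col(\omega,\mu)\times\bB$.

\begin{claim}
$\bL=\bL^0*\dot\bL^1$ is a $\mu$-base.
\end{claim}

\begin{proof}
Work in a $\sigma$-closed extension of $V[\bL^0]$ where $\mu^+$ is regular. There $\omega_1<\mu^+$, and the $S_\beta$ are still stationary, as they consist of points of cofinality $\omega$. Since $|\Col(\omega,\mu)|<\mu^+$, it suffices to show that $\bB$ is $\mu^+$-selective.

Given $(u,v)$, take $\beta$ above all ordinals it mentions. For $\alpha\in S_\beta$, choose $L_\alpha\in\mathcal L$ above $\beta$ with supremum $\alpha$, and let $e_\alpha=(u\cup\{L_\alpha\},v)$. Suppose $(u_\alpha,v_\alpha)\leq e_\alpha$ for $\alpha$ in a stationary set $S'$, and let $m(\alpha)<\mu^+$ be above all ordinals mentioned by this condition. Each interval of $v_\alpha$ misses $L_\alpha$, so it is either bounded below $\alpha$ or included in $(\alpha,m(\alpha))$. By Fodor's lemma we can shrink $S'$ so that the intervals of the first kind do not depend on $\alpha$, and so that $m(\alpha)<\alpha'$ for $\alpha<\alpha'$ in $S'$.

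For such $\alpha<\alpha'$, the two conditions are compatible unless $\bigcup u_{\alpha'}$ meets $(\alpha,m(\alpha))$. For a given $\alpha'$ this happens for only countably many $\alpha$. So we can recursively color $S'$ with $\omega_1$ colors in such a way that conditions of the same color are compatible. Some color is taken on a stationary set.
\end{proof}

Let $C_0$ be the union of the ladders occurring in the generic filter for $\bB$. It is unbounded in $\mu^+$. If a limit ordinal $\alpha<\mu^+$ is not the supremum of a ladder in $u$, then $\bigcup u$ is bounded below $\alpha$, and we can add an interval $(\beta,\alpha)$ to $v$. So, by density, every limit point of $C_0$ below $\mu^+$ is the supremum of some $L\in\mathcal L$ with $L\subseteq C_0$. The set $C=h[g[C_0]]$ is as required.
\end{proof}

\section{The Final Theorem}\label{final}

\begin{theorem}\label{main}
Suppose there is an inaccessible limit of supercompact cardinals. Then there is a generic extension in which $2^{\aleph_0}$ is the least weakly inaccessible cardinal, and the super tree property holds
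\begin{enumerate}
\item at every regular cardinal $\theta$ with $\aleph_2\leq\theta<\aleph_{\omega_1}$;
\item at every cardinal $\aleph_{\alpha+2}<2^{\aleph_0}$.
\end{enumerate}
\end{theorem}

\begin{proof}
Take $\mu$, $\bL$ and $C$ from Proposition \ref{base}. In $V[\bL]$ let
\[\mathcal K=\{\chi_\beta;\ \beta=0,\text{ or }\beta\in C,\text{ or }\sup C\leq\beta<\Lambda\}.\]
For $\gamma<\chi_0$ let $\rho(\gamma)=(\mu^+)^V$. For $\chi_0\leq\gamma<\Lambda$ consider $\nu=\sup(\mathcal K\cap(\gamma+1))$, and let $\rho(\gamma)=\nu$ if $\nu\in\mathcal K$, and $\rho(\gamma)=\nu^+$ otherwise. In $V$ fix Laver functions $\ell_\beta$ for the $\chi_\beta$, and let $\ell(\gamma)=\ell_\beta(\gamma)$ for the least $\beta$ with $\gamma<\chi_\beta$.

Define a mixed iteration $\bP$ of length $\Lambda$ over $\bL$, with $\gamma_0=|\bL|$. We let $\dot\bQ_\gamma$ be a name of least rank for
\begin{itemize}
\item $\Col(\rho(\gamma),\gamma)$, computed in $V[G_\gamma]$, if $\gamma>\rho(\gamma)$ is a successor ordinal;
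\item $\ell(\gamma)^{G_\gamma}$, if $\gamma$ is a limit ordinal and $\ell(\gamma)$ is a $\bP_\gamma$-name whose value is a $\rho(\gamma)$-directed closed poset;
\item the trivial poset in all other cases.
\end{itemize}
Let $G$ be generic for $\bP$.

\subsection*{Part 1: the cardinals}
Below a condition of $\bL$ that forces $\kappa\in\mathcal K$, the cardinal $\kappa$ is a cut. So the covering in Lemma \ref{cuts} holds for every $\kappa\in\mathcal K$. Together with Lemma \ref{ccc}, this shows that the following remain regular: $\mu^+$, the members of $\mathcal K$, the successors of the limit points of $\mathcal K$ below $\Lambda$, and $\Lambda$. The same argument applies inductively to each $\bP_\gamma$, so $\rho(\gamma)$ is regular in $V[G_\gamma]$.

For $\kappa\in\mathcal K$, the function $\rho(\gamma)$ has a constant value $\rho<\kappa$ on a final segment of $\kappa$, so $\kappa=\rho^+$ in $V[G]$. Hence, in $V[G]$, the members of $\mathcal K$ are exactly the cardinals $\aleph_{\alpha+2}<\Lambda$, and $\Lambda$ is the least weakly inaccessible. By Lemma \ref{ccc}, $2^{\aleph_0}=\Lambda$. The singular cardinals below $\aleph_{\omega_1}$ are the suprema of the sets $\{\chi_\beta;\ \beta\in C'\}$, for $C'$ a proper initial segment of $C$ of limit type.

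Let $\theta$ be as in (1) or (2), and let $\lambda\geq\theta$. Extend the iteration by one step, letting $\dot\bQ_\Lambda$ name $\Col(\theta,\lambda)$. By Lemma \ref{reduction}, it suffices to show that $\bP_{\Lambda+1}$ forces $\IT(\theta)$ below some condition of $G_0$. From now on $\bP$ denotes $\bP_{\Lambda+1}$.

\subsection*{Part 2: successors of singular cardinals}
Suppose $\theta=\nu^+$ with $\nu<\aleph_{\omega_1}$ singular. By Proposition \ref{base}, there is a $\mu$-good ladder $L\subseteq C$ with $\nu=\sup_{\beta\in L}\chi_\beta$. Below a condition of $G_0$ forcing $L\subseteq C$, the cardinals $\chi_0$ and $\chi_\beta$, $\beta\in L$, are cuts of $\bP$. So $\IT(\theta)$ is forced, by the definition of $\mu$-good.

\subsection*{Part 3: double successors}
Suppose $\theta=\kappa\in\mathcal K$. We restrict $\bL$ to a cone forcing this, so that $\kappa$ is a cut of $\bP$. Let $G$ now be any generic filter for $\bP$, and let $F$ and $d$ in $V[G]$ be an instance of $\IT(\kappa)$. Force further to get $G^\kappa$. Then
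\[V[G^\kappa]=V[G_\kappa][g][A],\]
where $g$ is generic for $\bT^\kappa$ and $A$ is generic for $\bA(X_{\Lambda+1}\setminus X_\kappa)$.

Take $\Theta$ larger than the transitive closures of $\bP$ and $\dot\bT^\kappa$. By Lemma \ref{laver}, there is $j:V\to M$ with critical point $\kappa$, $j(\kappa)>\Theta$, ${}^\Theta M\subseteq M$ and $j(\ell)(\kappa)=\dot\bT^\kappa$. We have $j(\bP)_\kappa=\bP_\kappa$. Since $\bT^\kappa$ is $\kappa$-directed closed and $j(\rho)(\kappa)<\kappa$, the iterand of $j(\bP)$ at stage $\kappa$ is $\bT^\kappa$. So $G_\kappa*g$ is generic for $j(\bP)_{\kappa+1}$.

In $M[G_\kappa*g]$, let $\bS=j(\bT)^{\kappa+1}$ be the term poset of \S\ref{term} for the rest of $j(\bP)$. Countable subsets of $M$ in this model are covered by sets of size less than $\kappa$ in $M$. So $\bS$ is $\sigma$-closed by Lemma \ref{closure}. It is also $\sigma$-closed in $V[G_\kappa*g]$, by the closure of $M$.

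If $t'\leq t$ in $\bT^\kappa$, then a single $p\in G_\kappa$ forces $t'(\gamma)\leq t(\gamma)$ for all $\gamma$. As $j(p)=p$, it follows that $j(t')\leq j(t)$ in $\bS$. Thus $j[g]\in M[G_\kappa*g]$ is a directed subset of $\bS$. Its members have domains above $j(\kappa)$, and it is covered by the set $j[\bT_{\geq\kappa}]\in M$, of size at most $\Theta$. By Lemma \ref{closure} with $\epsilon=j(\kappa)$, it has a lower bound $t^*$.

Force over $V[G^\kappa]$ with the missing coordinates to extend $j[A]$ to a generic $A'$ for $\bA(j(X_{\Lambda+1})\setminus X_{\kappa+1})$. Then force with $\bS$ below $t^*$ to get $s$. The filter $G_\kappa*g*(A'\times s)$ induces a generic $H\subseteq j(\bP)$. It contains $j(p)$ for all $p\in G^\kappa$, and these $p$ generate $G$. So $j$ lifts to
\[j:V[G]\to M[H].\]
The levels of $j(F)$ below $\kappa$ are those of $F$. Hence $b=j(d)(\kappa)$ is a cofinal branch of $F$, and it belongs to $V[G_\kappa*g][A'][s]$.

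We bring $b$ down in three steps. The model $V[G_\kappa*g]$ is an extension by a mixed iteration. There $\kappa$ is regular, $\aleph_1<\kappa\leq2^{\aleph_0}$, and every $\bA(X)$ is c.c.c., by Lemmas \ref{cuts} and \ref{ccc}. So Lemma \ref{known}(3) gives
\[b\in V[G_\kappa*g][A'].\]
The forcing that leads from $A$ to $A'$ has a c.c.c.\ square in $V[G_\kappa*g][A]$, so Lemma \ref{known}(2) gives
\[b\in V[G_\kappa*g][A]=V[G^\kappa].\]
Finally, Theorem \ref{second}, for the constant sequence $\kappa$, gives $b\in V[G]$.

For every club $E\subseteq\kappa$ in $V[G]$ we have $\kappa\in j(E)$ and $j(b)\restr\kappa=b=j(d)(\kappa)$. By elementarity, $b\restr\alpha=d(\alpha)$ for some $\alpha\in E$. This proves $\IT(\kappa)$, and with it the theorem.
\end{proof}

\end{document}
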